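\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\bthm#1{\vskip10pt\noindent{\bf#1}\space\bgroup\em}
\def\ethm{\egroup\vskip10pt}
\def\rem{\vskip10pt\noindent}
\def\qed{\hfill$\Box$\par}

\begin{document}

\begin{center}
{\bf GRAM MATRICES OF $q$-COMMUTATION RELATIONS, A TWO-SIDED INVERSION RECURSION AND POLYNOMIAL TIME RECOVERY OF MIXTURES OF MALLOWS MODELS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}. We prove that a mixture of $k$ Mallows models on $n$ items, with a fixed common dispersion $q<1$, can be recovered from random samples to accuracy $\varepsilon$ in time polynomial in $n$, $k$ and $1/\varepsilon$. The number of samples is polynomial in $k/\varepsilon$ and logarithmic in $n$. Nothing is assumed about the central rankings or their weights. Earlier bounds for arbitrary central rankings were at least exponential in $k$. The main tool is a two-sided form of the Meljanac--Svrtan recursion for the inverse of the Gram matrix of the $q$-commutation relations.\\[1ex]
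{\it Key words and phrases}. Mallows model, mixtures of rankings, Gram matrix, subdivisions, Young subgroups, population recovery.

\begin{center}{\Large\bf Introduction}\end{center}

In the Mallows model [Mal] with centre $\sigma\in S_n$ and dispersion $q\in(0,1)$, a ranking $\pi$ has probability proportional to $q^{d(\sigma,\pi)}$, where $d$ is Kendall's distance. A heterogeneous population is described by a mixture of $k$ such models, and one wants to find the centres and their weights from samples. Awasthi, Blum, Sheffet and Vijayaraghavan [ABSV] did this for $k=2$, and Chierichetti, Dasgupta, Kumar and Lattanzi [CDKL] for well separated centres. Liu and Moitra [LM] used Zagier's determinant [Zag] to obtain a polynomial algorithm for each fixed $k$. They allow each component its own dispersion, and show that exponential dependence on $k$ is then unavoidable. For a common known dispersion, Mao and Wu [MW] reduced the number of samples to a multiple of $\log n$, the multiple being still at least exponential in $k$. De, O'Donnell and Servedio [DOS] reached time $n^{O(\log k)}$ for several kinds of noise invariant under conjugation, and left open the Mallows model with Kendall's distance. To our knowledge no bound subexponential in $k$ was known for this model, even for the number of samples.

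We settle the problem for a common dispersion in THEOREM 2.5.2 [RECOVERY OF MIXTURES]. It gives $\ell^1$-error $\varepsilon$ with $(2k/\varepsilon)^{C}\log n$ samples and time $n^{O(1)}(2k/\varepsilon)^{C}$, where $C=O((1-q)^{-7})$. The matrix $(q^{d(\sigma,\pi)})$ is the Gram matrix of $n$-particle states for the $q$-commutation relations. Meljanac and Svrtan [MS], building on Bo\v zejko and Speicher [BSp], inverted it by recursions over subdivisions of $\{1,\dots,n\}$ into intervals, in which intervals get reversed. In Lemma 1.3.1 we centre such a recursion at an arbitrary position. Reversing $m$ letters carries the factor $q^{m(m-1)/2}$, which beats all other factors. This leads to THEOREM 1.5.1 [LOCAL INVERSION]: a comparison of two items in the {\em hidden} centre can be simulated on the sample at a cost independent of $n$.

In Section 2 we combine this with two devices from noisy population recovery on the cube. These are the filter of Lovett and Zhang [LZ] and the inclusion-exclusion over a downward closed family of De, Saks and Tang [DST]. We obtain THEOREM 2.3.2 [CONDITIONING], by which any $k$ rows of the normalized Gram matrix are polynomially well conditioned. Lemma 2.4.1 lets us construct the filter without knowing the centres and without a lower bound on the weights. The last section treats lower bounds, unknown dispersion and the eigenvalues of Zagier's matrix. We do not determine the best exponent $C$.

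\section{Mallows models, Gram matrices and local inversion}

\subsection{Mixtures and their moments}

Fix $n\ge2$ and $0<q<1$. In statements about running time $q$ is a given rational number. A {\em ranking} $\sigma\in S_n$ puts the item $\sigma(t)$ in position $t$. We use the following notations:
\begin{description}
\item[$l(g)=$] the number of inversions of $g\in S_n$;
\item[$d(\sigma,\pi)=$] $l(\sigma^{-1}\pi)$, the number of pairs of items which $\sigma$ and $\pi$ order differently;
\item[$K=$] the symmetric stochastic matrix with entries $q^{d(\sigma,\pi)}/[n]_q!$, where $[n]_q!=\prod_{j=1}^n(1+q+\dots+q^{j-1})$;
\item[$P_f(\pi)=$] $\sum_\sigma f(\sigma)K_{\sigma,\pi}$, for a real function $f$ on $S_n$;
\item[$\beta=$] $3/(1-q)$. We also put $r=1-1/\beta$, so that $q\le r^3$.
\end{description}
Constants in $O(\ )$ are absolute. The letter $C$ denotes various numbers which depend only on $q$ and are $O(\beta^7)$.

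A function is {\em $k$-sparse} if it has at most $k$ nonzero values. A {\em mixture of $k$ Mallows models} is a distribution $P_w$, where $w$ is a $k$-sparse probability vector.

A {\em comparison} is an ordered pair $e=(x,y)$ of distinct items. It {\em holds} in $\sigma$ if $x$ precedes $y$. For a set $E$ of comparisons, $\chi_E$ is the indicator of the rankings in which all of them hold. Functions are also regarded as diagonal matrices. For $h:S_n\to[0,1]$ we define the {\em moment}
$$\mu_f(E,h):=\sum_\sigma f(\sigma)\,\chi_E(\sigma)\,(Kh)(\sigma).$$
Here $\chi_E$ is evaluated at the centre, which is not observed. The aim of Section 1 is to estimate these moments from samples.

\subsection{Factorization along a subdivision}

Let $S_n$ act on functions by $(gh)(\pi)=h(\pi g)$. For a matrix $X$ let $|X|$ be the largest $\ell^1$-norm of a row. On the group algebra this is the $\ell^1$-norm. For a formal series $X=\sum_jX_jz^j$ of matrices put $\|X\|=\sum_j|X_j|r^j$. Both norms are submultiplicative.

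Put $T(g)=z^{l(g)}g$. For an interval $I=[a..b]$ let $S_I$ be the group of permutations fixing every point outside $I$, let $w_I$ be its longest element, and put
$$A_I=\sum_{g\in S_I}T(g),\qquad A_\emptyset=1,\qquad A=A_{[1..n]}.$$
At $z=q$ the matrix $A$ is the Gram matrix $[n]_q!\,K$.

Let $J=J_1\cdots J_p$ be a subdivision of $[1..n]$ into intervals, possibly empty. Every $g\in S_n$ is uniquely a product $uv$, where $u\in S_{J_1}\cdots S_{J_p}$ and $v^{-1}$ increases on each $J_i$. Moreover $l(g)=l(u)+l(v)$. If $\Gamma_J$ is the sum of $T(v)$ over these $v$, then
\begin{equation}
A=A_{J_1}\cdots A_{J_p}\Gamma_J,\qquad \|\Gamma_J\|=[n]_r!\Big/\prod_i[\,|J_i|\,]_r!\,.
\end{equation}
The second formula follows from the first because all coefficients are nonnegative. The factors $A_{J_i}$ commute. All these series have constant term $1$, so they are formally invertible.

For $I=[a..b]$ we write $\Gamma(I)$ for the series belonging to the subdivision $[1..a-1][a..b][b+1..n]$, and we abbreviate $\Gamma([t..t])$ to $\Gamma_t$.

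\subsection{A two-sided recursion}

\bthm{LEMMA 1.3.1. (Two-sided recursion):} For every position $t\in[1..n]$,
$$\sum_{I\ni t}(-1)^{|I|-1}\,T(w_I)\,\Gamma(I)=1,$$
where the sum is over the intervals $I\subseteq[1..n]$ containing $t$.
\ethm
{\bf Proof.} For $I=[a..b]$, the product $T(w_I)\Gamma(I)$ is the sum of $T(g)$ over those $g$ for which $g^{-1}$ increases on $[1..a-1]$, decreases on $I$ and increases on $[b+1..n]$. In terms of the descent set $D$ of $g^{-1}$, the condition is
$$[a..b-1]\subseteq D\subseteq[a-1..b].$$
For $g=id$ only $I=[t..t]$ qualifies. A permutation $g\ne id$ occurs only if $D$ is an interval $[i..j]$ with $i\le j$. The condition then says that $a\in\{i,i+1\}$ and $b\in\{j,j+1\}$. So the coefficient of $T(g)$ is
$$\Big(\sum_{a\in\{i,i+1\},\ a\le t}(-1)^a\Big)\Big(\sum_{b\in\{j,j+1\},\ b\ge t}(-1)^b\Big).$$
The first factor vanishes unless $t=i$, and the second unless $t=j+1$. Since $i\le j$, the product is zero.~\qed

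\rem{\bf Example 1.3.2.} Let $n=3$, $t=2$, and let $s_1,s_2$ be the adjacent transpositions. With $w_0=s_1s_2s_1$ the lemma reads
$$A-(zs_1+z^2s_1s_2+z^3w_0)-(zs_2+z^2s_2s_1+z^3w_0)+z^3w_0=1.$$

When $t$ is an endpoint, Lemma 1.3.1 is the short recursion of [MS, Lemma 2.2.12], up to conventions. That case gives the following estimate.

\bthm{COROLLARY 1.3.3.} For every nonempty interval $I$ we have $\|A_I^{-1}\|\le(4\beta)^{|I|-1}$.
\ethm
{\bf Proof.} The norm depends only on $m=|I|$. Call it $x_m$, so that $x_1=1$. For $m\ge2$ apply the lemma in $S_m$ with $t=m$, and multiply on the right by $A_{[1..m]}^{-1}$. By (1),
$$\big(1+(-1)^mT(w_{[1..m]})\big)A_{[1..m]}^{-1}=\sum_{a=2}^m(-1)^{m-a}\,T(w_{[a..m]})\,A_{[a..m]}^{-1}A_{[1..a-1]}^{-1}.$$
The first factor has an inverse of norm at most $1/(1-r)=\beta$. Hence $x_m\le\beta\sum_{j=1}^{m-1}x_jx_{m-j}$. By induction $x_m/\beta^{m-1}$ is at most the Catalan number $\frac1m\binom{2m-2}{m-1}\le4^{m-1}$.~\qed

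\subsection{The inverse of $\Gamma_t$}

Let $\Omega_{t,j}$ be the set of permutations of length at most $j$ which fix every point outside $[t-j..t+j]$. Counting inversion tables gives $|\Omega_{t,j}|\le\binom{3j}{j}\le8^j$.

\bthm{PROPOSITION 1.4.1.} For all $n$ and $t$ the following hold.\\
i) $\|\Gamma_t^{-1}\|\,\|\Gamma_t\|\le B:=2\beta\exp(2\beta+2\beta\log^2(4\beta))$.\\
ii) The coefficients of $z^j$ in $\Gamma_t$ and $\Gamma_t^{-1}$ are supported on $\Omega_{t,j}$. They can be computed in time $2^{O(j)}n^{O(1)}$.
\ethm
{\bf Proof.} i) Multiply Lemma 1.3.1 on the right by $\Gamma_t^{-1}=A^{-1}A_{[1..t-1]}A_{[t+1..n]}$. Using (1) we get
$$\Gamma_t^{-1}=\sum_{I=[a..b]\ni t}(-1)^{b-a}\,T(w_I)\,A_I^{-1}\,\big(A_{[1..a-1]}^{-1}A_{[1..t-1]}\big)\big(A_{[b+1..n]}^{-1}A_{[t+1..n]}\big).$$
By (1), applied in $S_{[1..t-1]}$ and $S_{[t+1..n]}$, the two brackets have norms at most $\beta^{t-a}$ and $\beta^{b-t}$. At most $j+1\le2^j$ intervals of size $j+1$ contain $t$, and for each of them $\|T(w_I)\|=r^{j(j+1)/2}\le e^{-j^2/(2\beta)}$. Corollary 1.3.3 now gives
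$$\|\Gamma_t^{-1}\|\le\sum_{j\ge0}(8\beta^2)^je^{-j^2/(2\beta)}\le2\max_{x\ge0}\,(4\beta)^{2x}e^{-x^2/(2\beta)}=2e^{2\beta\log^2(4\beta)}.$$
Again by (1), $\|\Gamma_t\|\le\beta\prod_{j\ge1}(1-r^j)^{-1}$. The logarithm of this product is
$$\sum_{m\ge1}\frac{r^m}{m(1-r^m)}\le\sum_{m\ge1}\frac{\beta}{m^2}\le2\beta.$$

ii) Let $y$ have length $j$ and increase on $[1..t-1]$ and on $[t+1..n]$. Suppose that the least point $i$ moved by $y$ is smaller than $t$. Then $y(i')>i'$ for all $i'\in[i..t-1]$, so each such $i'$ is the left end of an inversion. Hence $t-i\le j$. The same argument applies to the right of $t$, so $y^{-1}\in\Omega_{t,j}$. This proves the claim on the support for $\Gamma_t=\sum_jG_jz^j$.

The coefficients of $\Gamma_t^{-1}$ satisfy $G'_0=1$ and $G'_j=-\sum_{i<j}G'_iG_{j-i}$. Since $\Omega_{t,i}\Omega_{t,j-i}\subseteq\Omega_{t,j}$, the remaining claims follow.~\qed

\subsection{Comparisons in the hidden centre}

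Put $\Lambda:=2\beta^2B$. Then $\log\Lambda=O(\beta\log^2\beta)$, and $\Lambda$ does not depend on $n$.

\bthm{THEOREM 1.5.1. [LOCAL INVERSION]} For every set $E$ of $m$ comparisons there is a matrix $Y_E$ with
$$KY_E=\chi_EK,\qquad |Y_E|\le\Lambda^m.$$
Consequently, for all $f$ and all $h:S_n\to[0,1]$,
\begin{equation}
\mu_f(E,h)=\sum_\pi P_f(\pi)\,(Y_Eh)(\pi),\qquad |(Y_Eh)(\pi)|\le\Lambda^m.
\end{equation}
Given $\pi$ and an integer $L\ge0$, one can list in time $2^{O(L+m)}n^{O(1)}$ the nonzero entries of a vector within $\ell^1$-distance $r^L\Lambda^m$ of row $\pi$ of $Y_E$.
\ethm
{\bf Proof.} Let $e=(x,y)$. Write $\chi_{\{e\}}=\sum_t\psi_t$, where $\psi_t$ is the indicator that $x$ is in position $t$ and $y$ comes later. Permuting the positions before $t$, or those after $t$, does not change $\psi_t$. So $\psi_t$ commutes with $A_{[1..t-1]}A_{[t+1..n]}=A\Gamma_t^{-1}$. Therefore the series
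$$Y_e(z):=\sum_{t=1}^n\Gamma_t^{-1}\psi_t\Gamma_t=\sum_jY_{e,j}z^j$$
satisfies $AY_e(z)=\chi_{\{e\}}A$.

By Prop.\ 1.4.1 i), each $t$ contributes a matrix of norm at most $Br^{-j}$ to $Y_{e,j}$. By Prop.\ 1.4.1 ii), it contributes to row $\pi$ only if $\psi_t(\pi g)\ne0$ for some $g\in\Omega_{t,j}$. In that case $g(t)=\pi^{-1}(x)$, so $|t-\pi^{-1}(x)|\le j$. Thus at most $2j+1$ values of $t$ contribute to a given row, and
\begin{equation}
\sum_jr^{2j}|Y_{e,j}|\le B\sum_j(2j+1)r^j\le2\beta^2B=\Lambda.
\end{equation}
Let $Y_E$ be the product of the series $Y_e(z)$, $e\in E$, in any order, evaluated at $z=q$. Since $q\le r^3$, estimate (3) gives convergence and the bound $\Lambda^m$. It also shows that the terms of degree greater than $L$ contribute at most $r^L\Lambda^m$. The relation $KY_E=\chi_EK$ follows one factor at a time, and it implies (2).

Finally, a row of $Y_{e,j}$ is a sum of at most $(2j+1)(j+1)8^j\le48^j$ terms, which Prop.\ 1.4.1 ii) computes. A total degree at most $L$ can be distributed among $m$ factors in at most $2^{L+m}$ ways. This gives the running time.~\qed

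\rem{\bf Example 1.5.2.} For $n=2$, in the basis $12,21$,
$$Y_{\{(1,2)\}}=\frac1{1-q^2}\begin{pmatrix}1&q\\-q&-q^2\end{pmatrix}.$$
In general $Y_E=K^{-1}\chi_EK$. The norm $|K^{-1}|$ itself grows exponentially with $n$ (see 3.1), so the theorem depends on cancellation between the two outer factors.

\section{Recovery of a mixture}

\subsection{Parameters and an auxiliary polynomial}

Put $c=(1-q)^2/16$, and let $\nu$ be the least positive integer with $c\nu\ge3(1+\log\nu)^2+1$. Then $\nu\ge64$ and $\nu=O(\beta^2\log^2\beta)$. Given $k\ge1$ and a precision $0<\xi\le1$, put
$$s=\lceil\log(8k/\xi)\rceil,\qquad R=\nu^2s,\qquad H=kR,\qquad W=k\,e^{3s\nu(1+\log\nu)^2},$$
$$\kappa=e^{-cR},\qquad\theta=\kappa/k,\qquad\eta=\theta/(4H^2).$$
We shall use the inequalities
\begin{equation}
H\le W,\qquad\kappa W\le ke^{-s}\le\xi/8,\qquad(1+8H^2/\theta)^k<2^H.
\end{equation}
The first holds because $R\le e^{\nu s}$, and the second by the choice of $\nu$ and $s$. For the third, note that
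$$\log(1+8H^2/\theta)\le\log(9k^3R^2e^{cR})\le6s+2\nu s+R/16<R\log2.$$

The next lemma is a standard construction from approximate inclusion-exclusion (cf.\ [KLS]).

\bthm{LEMMA 2.1.1.} There is an explicit polynomial $Q(x)=\sum_{j=0}^RQ_j\binom xj$ with rational coefficients such that
$$Q(0)=1,\qquad|Q(i)|\le\xi/4\quad(i=1,\dots,R),\qquad k\sum_j|Q_j|\binom Rj\le W.$$
\ethm
{\bf Proof.} Let $m=\lceil s\nu(1+\log\nu)\rceil$, let ${\rm Ch}_m$ be the Chebyshev polynomial of the first kind, and put
$$Q(x)=\frac{{\rm Ch}_m\big(\frac{R+s-2x}{R-s}\big)}{{\rm Ch}_m\big(\frac{R+s}{R-s}\big)}\prod_{i=1}^{s-1}\Big(1-\frac xi\Big).$$
Then $Q(0)=1$ and $Q$ vanishes at $1,\dots,s-1$. The denominator is at least $\frac12\big(\frac{\nu+1}{\nu-1}\big)^m\ge\frac12e^{2m/\nu}\ge\frac12(e\nu)^{2s}$. At an integer $x\in[s..R]$ the numerator has modulus at most $1$, and the product has modulus $\binom{x-1}{s-1}\le\binom Rs\le(e\nu^2)^s$. Hence $|Q(x)|\le2e^{-s}\le\xi/4$.

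The degree $M$ of $Q$ is at most $2s\nu(1+\log\nu)\le R$. Since $Q_j$ is the $j$-th difference of $Q$ at $0$, we have $|Q_j|\le2^j$. Thus
$$\sum_{j\le M}|Q_j|\binom Rj\le(2\nu)^M(1+1/\nu)^R\le(2\nu)^Me^{s\nu}\le W/k.$$
\qed

\subsection{Majority tests}

Take $\lceil R/2\rceil$ comparisons, no two of which share an item. The associated {\em test} is the function $\phi$ with $\phi(\pi)=1$ if fewer than half of them hold in $\pi$, and $\phi(\pi)=0$ otherwise.

\bthm{LEMMA 2.2.1.} If none of these comparisons holds in $\sigma$, then $(K\phi)(\sigma)\ge1-\kappa$. If all of them hold in $\sigma$, then $(K\phi)(\sigma)\le\kappa$.
\ethm
{\bf Proof.} Draw $\pi$ from row $\sigma$ of $K$. Call one of the $m=\lceil R/2\rceil$ pairs {\em wrong} if $\pi$ and $\sigma$ order it differently. Exchanging the two items of a wrong pair in $\pi$ lowers $d(\sigma,\pi)$ by at least one, and preserves the order within every other pair. So, conditionally on the status of the other pairs, a pair is wrong with probability at most $q/(1+q)$. The number of wrong pairs is therefore dominated by a binomial variable. By Hoeffding's inequality it reaches $m/2$ with probability at most $e^{-m(1-q)^2/8}\le\kappa$. Both claims follow.~\qed

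\subsection{Isolation of one ordering}

Let $u=u_1\cdots u_p$ be an ordering of some of the items. Put
$$\Delta=\{(u_{i+1},u_i):1\le i<p\},\qquad D(\sigma)=\{e\in\Delta:e\hbox{ holds in }\sigma\}.$$
Then $\sigma$ extends $u$ exactly when $D(\sigma)=\emptyset$. We write $f[u]$ for the sum of $f$ over all such $\sigma$. Call $\sigma$ {\em far} if $|D(\sigma)|\ge R$, and {\em near} otherwise.

From each $R$-element set $E\subseteq\Delta$ we select, by a fixed rule, $\lceil R/2\rceil$ comparisons whose indices $i$ have the same parity. They define a test $\phi_E$. For a family ${\cal E}$ of such sets put $h_{\cal E}=\prod_{E\in{\cal E}}\phi_E$. By Lemma 2.2.1,
\begin{equation}
(Kh_{\cal E})(\sigma)\le\kappa\quad\hbox{if $D(\sigma)$ contains a member of ${\cal E}$}.
\end{equation}
For a $k$-sparse $f$, let ${\cal F}$ consist of $\emptyset$ and of all subsets of the sets $D(\sigma)$ with $\sigma$ near and $f(\sigma)\ne0$. By Lemma 2.1.1,
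\begin{equation}
\sum_{E\in{\cal F}}|Q_{|E|}|\le W.
\end{equation}

\bthm{PROPOSITION 2.3.1.} Let $f$ be $k$-sparse, and let $h=h_{\cal E}$ with $|{\cal E}|\le H$. Suppose that
\begin{equation}
\sum_{\sigma\ {\rm far}}|f(\sigma)|\,(Kh)(\sigma)\le2\kappa\|f\|_1.
\end{equation}
Then
$$\Big|\sum_{E\in{\cal F}}Q_{|E|}\,\mu_f(E,h)-f[u]\Big|\le\frac\xi2\,\|f\|_1.$$
\ethm
{\bf Proof.} The sum equals $\sum_\sigma f(\sigma)(Kh)(\sigma)F(\sigma)$, where $F=\sum_{E\in{\cal F}}Q_{|E|}\chi_E$. By (6), (7) and (4), the far rankings contribute at most $2\kappa W\|f\|_1\le\xi\|f\|_1/4$ in modulus.

If $\sigma$ is near and $f(\sigma)\ne0$, then all subsets of $D(\sigma)$ belong to ${\cal F}$, so $F(\sigma)=Q(|D(\sigma)|)$. For $D(\sigma)\ne\emptyset$ this has modulus at most $\xi/4$. For $D(\sigma)=\emptyset$ it equals $1$, and $1\ge(Kh)(\sigma)\ge1-H\kappa\ge1-\xi/8$ by Lemma 2.2.1. So the near rankings contribute $f[u]$ with an error at most $\xi\|f\|_1/4$.~\qed

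\bthm{THEOREM 2.3.2. [CONDITIONING]} For all $n$ and $k$, every $k$-sparse real function $f$ on $S_n$ satisfies
$$\|P_f\|_1\ge(2k)^{-C}\|f\|_1.$$
\ethm
{\bf Proof.} Take $\xi=1/k$, and let $u$ be a ranking at which $|f|$ is largest. Then $|f[u]|\ge\|f\|_1/k$. Form ${\cal E}$ by choosing one $R$-element subset of $D(\sigma)$ for each far $\sigma$ in the support of $f$. By (5), condition (7) holds. Prop.\ 2.3.1, together with (2) and (6), gives
$$\|f\|_1/(2k)\le W\Lambda^R\|P_f\|_1.$$
Since $s=O(\log2k)$, we have $2kW\Lambda^R\le(2k)^C$.~\qed

\subsection{Covering unknown centres}

The families ${\cal E}$ and ${\cal F}$ in the last proof depend on the support, which an algorithm does not know. We now construct substitutes from approximate moments.

Call $(E,h)$ {\em admissible} if $|E|\le2R$ and $h$ is a product of at most $H$ tests, the empty product being $1$. Let $w$ be a $k$-sparse probability vector. An {\em oracle} for $w$ supplies, for every admissible pair, a rational number $\tilde\mu(E,h)$ with $O(\log(1/\eta))$ digits which is within $\eta$ of $\mu_w(E,h)$.

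The following lemma rests on the fact that $\dim L^2(w)\le k$. Small spanning families of conjunctions are used in a related way by Chen and Moitra [CM].

\bthm{LEMMA 2.4.1.} Let ${\cal L}$ be a list of sets of at most $R$ comparisons. With an oracle for $w$ one can select, in time polynomial in $|{\cal L}|$, $H$ and $n$, fewer than $H$ members of ${\cal L}$ with the following property. If $w(\sigma)\ge\theta$ and $\chi_E(\sigma)=1$ for some $E\in{\cal L}$, then $\chi_{E'}(\sigma)=1$ for some selected $E'$.
\ethm
{\bf Proof.} In $L^2(w)$ the vectors $\chi_E$ have norm at most $1$, and $G(E,E'):=\tilde\mu(E\cup E',1)$ is within $\eta$ of $\langle\chi_E,\chi_{E'}\rangle$. Put $\tau=\theta/(2H)$, so that $H\eta=\tau/2$.

Go through the list. Suppose that $E_1,\dots,E_m$ have been selected, with $m<H$. Reject the next set $E$ if there are $x_1,\dots,x_m\in[-1,1]$ with
$$\Big|G(E,E')-\sum_ix_iG(E_i,E')\Big|\le\tau\quad\hbox{for all }E'\in\{E,E_1,\dots,E_m\}.$$
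Otherwise select it. This is decided by linear programming. Write $y=\chi_E-\sum_ix_i\chi_{E_i}$.

If $E$ is rejected, then $|\langle y,\chi_{E'}\rangle|\le3\tau/2$ for all these $E'$. Hence $\langle y,y\rangle\le3H\tau/2<\theta$. A ranking $\sigma$ with $\chi_E(\sigma)=1$ and all $\chi_{E_i}(\sigma)=0$ has $y(\sigma)=1$, so it must have $w(\sigma)<\theta$. This gives the stated property.

If $E$ is selected, then $y$ has norm greater than $\tau/2$ for every choice of $x_i\in[-1,1]$. Suppose that $H$ sets get selected. Any two of the $2^H$ subset sums of $\chi_{E_1},\dots,\chi_{E_H}$ are then more than $\tau/2$ apart, as one sees from the last index at which they differ. These sums lie in a ball of radius $H$ in dimension at most $k$. Comparing volumes gives $2^H\le(1+4H/\tau)^k$, contrary to (4).~\qed

\subsection{The algorithm}

\bthm{PROPOSITION 2.5.1. (An algorithm for $w[u]$):} Given an ordering $u$ of some of the items and an oracle for $w$, one can compute $w[u]$ with error at most $\xi$ in time $n^{O(1)}(2k/\xi)^C$.
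\ethm
{\bf Proof.} {\em Step 1.} Put ${\cal E}_0=\{\emptyset\}$. For $j<R$ obtain ${\cal E}_{j+1}$ by applying Lemma 2.4.1 to the list of all sets $E\cup\{e\}$ with $E\in{\cal E}_j$ and $e\in\Delta\setminus E$. Let $\sigma$ be far, with $w(\sigma)\ge\theta$. A subset of $D(\sigma)$ of size $j<R$ can be enlarged inside $D(\sigma)$. So, by induction, $D(\sigma)$ contains a member of each ${\cal E}_j$. Put $h=h_{{\cal E}_R}$. By (5),
\begin{equation}
\sum_{\sigma\ {\rm far}}w(\sigma)(Kh)(\sigma)\le\kappa+k\theta=2\kappa.
\end{equation}

{\em Step 2.} Put ${\cal G}_0=\{\emptyset\}$. For $j<R$ let ${\cal G}_{j+1}$ consist of the sets $E\cup\{e\}$, with $E\in{\cal G}_j$ and $e\in\Delta\setminus E$, for which $\tilde\mu(E\cup\{e\},h)>3\kappa$. Let ${\cal G}$ be the union of the ${\cal G}_j$. The algorithm returns
$$\sum_{E\in{\cal G}}Q_{|E|}\,\tilde\mu(E,h).$$

Since $\eta\le\kappa$, a nonempty $E\in{\cal G}$ has $\mu_w(E,h)>2\kappa$. By (8) it lies in $D(\sigma)$ for some near $\sigma$ in the support of $w$. Hence ${\cal G}\subseteq{\cal F}$ and $|{\cal G}|\le k2^R$, which gives the running time.

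The moment $\mu_w(E,h)$ can only increase when $E$ is replaced by a subset. So every $E\in{\cal F}$ with $\mu_w(E,h)>4\kappa$ belongs to ${\cal G}$. By (6), the returned number differs from $\sum_{E\in{\cal F}}Q_{|E|}\mu_w(E,h)$ by at most $4\kappa W\le\xi/2$. By (8) and Prop.\ 2.3.1, the latter sum is within $\xi/2$ of $w[u]$.~\qed

\medskip
We come to the main result.

\bthm{THEOREM 2.5.2. [RECOVERY OF MIXTURES]} Let $0<q<1$. There are a number $C=O((1-q)^{-7})$ and an algorithm with the following property. Let $w$ be any $k$-sparse probability vector on $S_n$, and let $0<\varepsilon,\delta\le1/2$. Given $q,k,\varepsilon,\delta$ and
$$N=\lceil(2k/\varepsilon)^C\log(n/\delta)\rceil$$
independent samples from $P_w$, the algorithm runs in time $n^{O(1)}(2k/\varepsilon)^C\log(1/\delta)$. With probability at least $1-\delta$ it returns a nonnegative vector $\hat w$ such that
$${\rm supp}\,\hat w\subseteq{\rm supp}\,w,\qquad\|\hat w-w\|_\infty\le\varepsilon/k,\qquad\|\hat w-w\|_1\le\varepsilon.$$
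In particular, every centre of weight greater than $\varepsilon/k$ is found exactly.
\ethm
{\bf Proof.} Take $\xi=\varepsilon/(2k)$. We first build an oracle. There are at most $n^{2(2R+HR)}$ admissible pairs. By (2) and Hoeffding's inequality, the sample mean of $Y_Eh$ misses $\mu_w(E,h)$ by more than $\eta/3$ with probability at most $2\exp(-N\eta^2/(18\Lambda^{4R}))$. The numbers $HR$, $\Lambda^R$ and $1/\eta$ are all at most $(2k/\varepsilon)^C$. So, for $N$ as stated, with probability at least $1-\delta$ all admissible sample means are accurate at once. The same samples therefore serve for all queries, including those chosen adaptively.

A sample mean is computed only when it is requested. We use Theorem 1.5.1 with
$$L=\lceil\beta\log(3\Lambda^{2R}/\eta)\rceil=O(s\beta^6\log^6\beta),$$
which causes a further error at most $\eta/3$, and round the result within $\eta/3$. One query takes time $Nn^{O(1)}(2k/\varepsilon)^C$.

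Now we extend and prune, as in [DRWY], inserting one item at a time, as in [MW]. Let $U_1$ consist of the only ordering of the item $1$. Given a set $U_p$ of orderings of $1,\dots,p$, insert the item $p+1$ into each of them in all possible ways. Estimate $w[u]$ for each resulting $u$ by Prop.\ 2.5.1, and put $u$ into $U_{p+1}$ if the estimate exceeds $\xi$.

Every retained $u$ has $w[u]>0$, so $|U_p|\le k$. At most $kn^2$ estimates are therefore made. Deleting an item from $u$ cannot decrease $w[u]$. So, by induction, $U_p$ contains every ordering $u$ of $1,\dots,p$ with $w[u]>2\xi$. Let $\hat w$ be given by the estimates on $U_n$ and be zero elsewhere. Then ${\rm supp}\,\hat w\subseteq{\rm supp}\,w$ and $\|\hat w-w\|_\infty\le2\xi$, which gives the $\ell^1$ bound too. On the exceptional event we stop the algorithm when the time bound is reached.~\qed

\section{Applications}

\subsection{Population recovery and lower bounds}

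Let $2m\le n$. For $x\in\{0,1\}^m$ let $\sigma_x$ be obtained from the identity by exchanging the items $2i-1$ and $2i$ whenever $x_i=1$. Put $y_i(\pi)=1$ if $2i$ precedes $2i-1$ in $\pi$, and $y_i(\pi)=0$ otherwise. Then
\begin{equation}
d(\sigma_x,\pi)=d'(\pi)+\#\{i:x_i\ne y_i(\pi)\},
\end{equation}
where $d'(\pi)$ depends neither on $x$ nor on the order within these pairs in $\pi$. So a sample with centre $\sigma_x$ amounts to the string $x$ with its bits flipped independently with probability $q/(1+q)$, together with independent data whose law does not depend on $x$.

Thus noisy population recovery, solved in polynomial time in [DST], is the special case of Theorem 2.5.2 in which all centres have the form $\sigma_x$. It also follows that the factor $\log n$ is necessary already for $k=1$, since $\lfloor n/2\rfloor$ independent noisy bits must all be found. The familiar parity example (cf.\ [LM], [MW]) shows that the exponent of $k$ has to depend on $q$.

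\bthm{PROPOSITION 3.1.1.} Let $k=2^{m-1}$, $2m\le n$ and $\gamma=\log_2\frac{1+q}{1-q}$. Any algorithm which recovers every mixture of $k$ Mallows models with $\ell^1$-error at most $1/2$ in $w$, with probability at least $3/4$, needs at least $(2k)^\gamma/2$ samples.
\ethm
{\bf Proof.} Let $w$ and $w'$ be uniform on the $\sigma_x$ with $\sum x_i$ even and odd, respectively. By (9), $|P_w-P_{w'}|=\big(\frac{1-q}{1+q}\big)^m(P_w+P_{w'})$ pointwise. So the total variation distance between the laws of $N$ samples is at most $N(2k)^{-\gamma}$. Since $\|w-w'\|_1=2$, the algorithm distinguishes the two laws, and this distance must be at least $1/2$.~\qed

\subsection{Unknown dispersion}

If $q$ is unknown, then $w$ need not be determined by $P_w$, as the case $n=2$ shows. The distribution itself can still be learned.

\bthm{COROLLARY 3.2.1.} Suppose only that $q\le q_0$ for a given $q_0<1$. With $(2k/\varepsilon)^{C(q_0)}\log n$ samples and in time $n^{O(1)}(2k/\varepsilon)^{C(q_0)}$ one can find, with probability at least $9/10$, a mixture of $k$ Mallows models within $O(\varepsilon)$ of $P_w$ in total variation.
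\ethm
{\bf Proof.} The derivative in $q$ of a row of $K$ has $\ell^1$-norm at most $2\frac{d}{dq}\log[n]_q!\le2n/(1-q)^2$. Let $N$ suffice in Theorem 2.5.2 for $\delta=1/40$ and all $q\le q_0$. Choose a rational grid in $(0,q_0]$ of mesh $\varepsilon(1-q_0)^2/(40nN)$. Replacing $q$ by the nearest grid point changes the law of $N$ samples by at most $1/40$ in total variation. Run the algorithm at every grid point and normalize the nonzero outputs. With probability at least $19/20$, one of the resulting mixtures is within $O(\varepsilon)$ of $P_w$.

Now we use hypothesis selection [DK]. Suppose that $m$ distributions can be sampled and evaluated efficiently, and that one of them is within $\varepsilon$ of an unknown distribution. Then $O(\varepsilon^{-2}\log m)$ samples and polynomial time suffice to choose one within $O(\varepsilon)$, with probability at least $19/20$. This applies because a Mallows model has explicit probabilities and is sampled through the independent entries of an inversion table.~\qed

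\subsection{Eigenvalues of Zagier's matrix}

The method of [DOS] requires lower bounds for the noise operator on irreducible representations with a long first row. For the Mallows model we obtain such a bound independent of $n$.

\bthm{THEOREM 3.3.1.} Let $\lambda$ be a partition of $n$ with $\lambda_1\ge n-m$, where $0\le m<n$. In the irreducible representation of type $\lambda$, every eigenvalue of $\sum_gq^{l(g)}g/[n]_q!$ is at least $\Lambda^{-m}$.
\ethm
{\bf Proof.} By Young's rule this representation occurs in the space of functions of the positions of the items $1,\dots,m$. Such a function has the form
$$F=\sum_{t_1,\dots,t_m}F(t_1,\dots,t_m)\prod_{x=1}^m\psi_{x,t_x},$$
where $\psi_{x,t}$ is the indicator of $\sigma(t)=x$. Let $Y_{x,t}$ be $\Gamma_t^{-1}\psi_{x,t}\Gamma_t$ at $z=q$. The proof of Theorem 1.5.1 shows that $KY_{x,t}=\psi_{x,t}K$, and that the $\ell^1$-norms of a given row of $Y_{x,t}$, summed over $t$, total at most $\Lambda$. Hence
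$$G=\sum_{t_1,\dots,t_m}F(t_1,\dots,t_m)\,Y_{1,t_1}\cdots Y_{m,t_m}1$$
satisfies $KG=F$ and $\|G\|_\infty\le\Lambda^m\|F\|_\infty$. The matrix $K$ is positive definite [Zag]. If $KF=\omega F$ with $F\ne0$, then $\omega>0$ and $G=F/\omega$, so $\omega\ge\Lambda^{-m}$.~\qed

\end{document}
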